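\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}

\title[Sharpness of the $d\log d$ bound]{Sharpness of the $d\log d$ weak type bound for high dimensional maximal operators defined by off-center convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} 42B25, 52A23}

\begin{abstract}
Stein and Str\"omberg proved that the maximal operator defined by a symmetric convex body in $\R^d$ has weak type $(1,1)$ constant $O(d\log d)$. This bound holds for all convex bodies containing the origin, and we show that in this class it is optimal. In fact, in every dimension there are a symmetric convex body $K$ and a boundary point $e$ such that, for all $\varepsilon\in(0,1)$, the constant associated to $K+\varepsilon e$ is at least $c\,\varepsilon\, d\log d$. Thus the order $d\log d$ is attained by asymmetric norms that are as close to being symmetric as one wishes. It is also attained by Lebesgue measure and certain homogeneous, translation invariant metrics on $\R^d$. The exactly centered case $\varepsilon=0$ remains open.
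\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$ be a convex body containing the origin. The Hardy-Littlewood maximal operator associated to $K$ acts on locally integrable functions by
\begin{equation}\label{HL}
M_Kf(x):=\sup_{r>0}\frac{1}{|rK|}\int_{x+rK}|f(y)|\,dy,
\end{equation}
where $|\cdot|$ stands for Lebesgue measure. We denote by $c(K)$ the least constant such that $\lambda|\{M_Kf\ge\lambda\}|\le c(K)\|f\|_1$ for all $f\in L^1(\R^d)$ and all $\lambda>0$. When $K=-K$, this is the centered operator of the norm whose unit ball is $K$. We are interested in how large $c(K)$ can be in terms of $d$.

The Vitali covering argument gives a bound exponential in $d$. If Lebesgue measure is replaced by other measures, exponential growth does occur. This is so for euclidean balls and many radial measures, as shown by J. M. Aldaz \cite{A1} and by Aldaz and J. P\'erez L\'azaro \cite{AlPe}. For Lebesgue measure the situation is much better. E. M. Stein and J. O. Str\"omberg \cite{StSt} proved in 1983 that
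\begin{equation}\label{SS}
c(K)\le C\,d\log d
\end{equation}
for every symmetric convex body, and that $c(K)\le Cd$ for the euclidean ball. The second bound has recently been lowered to $O(\sqrt d\log d)$ by D. Spector and C. B. Stockdale \cite{SpSt}. Symmetry is not needed for (\ref{SS}), cf. Proposition \ref{upper} below.

The lower bounds in the literature are far from (\ref{SS}). Aldaz \cite{A2} showed that the constants for cubes tend to infinity with $d$. G. Aubrun \cite{Au} obtained the rate $(\log d)^{1-o(1)}$, and A. S. Iakovlev and Str\"omberg \cite{IaSt} the rate $d^{1/4}$. The work closest to ours is that of A. Naor and T. Tao \cite{NaTa}. They extended (\ref{SS}) to Ahlfors-David regular metric measure spaces and proved that it is sharp in that generality, by means of a specially built metric on an abelian group. As they observe, any improvement of (\ref{SS}) must therefore use the geometry of the balls.

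We prove here that (\ref{SS}) is sharp already for Lebesgue measure and the dilates of a single convex body:
\begin{equation}\label{main}
c\,d\log d\le\sup_{0\in K\subset\R^d}c(K)\le C\,d\log d .
\end{equation}
The extremal bodies are small translates of a symmetric one. By Theorem \ref{theoremmain}, there are a norm on $\R^d$ and a unit vector $e$ such that averaging over the balls $B(x+\varepsilon re,r)$, $r>0$, gives a weak type constant of at least $c\,\varepsilon\,d\log d$. So the bound of Stein and Str\"omberg cannot be improved once the balls may be off-center by a fixed fraction of the radius, however small. The same is true if we keep symmetry and relax convexity by a fixed small amount, cf. Corollary \ref{metric}, which yields examples of the Naor-Tao type on $\R^d$ itself. We do {\em not} determine the order of growth for bodies with $K=-K$.

The factor $d$ in the lower bound is the easy one. A symmetric body can have most of its mass in a slab of relative width $1/d$. After a translation, the dilates of this slab sweep through about $d$ disjoint positions each time the radius doubles. This is the familiar obstruction for tangential approach regions and moving averages, cf. \cite{NaSt}, \cite{BJR}.

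The difficulty is to collect such a contribution, {\em at one and the same level}, from $\log d$ different dyadic scales. The average across the slab decays like $1/r$, and the remaining variables must make up for this. So we need a log-concave kernel and a periodic function of mean one whose averages at radius $r$ are of size $r$ on a set of density $1/r$. In other words, the averages must become {\em less} uniform as the radius grows, and must be extremal for Chebyshev's inequality, for many $r$ between $1$ and a power of $d$.

Such a pair is built in Proposition \ref{growth}. We perturb the gaussian density so that it resonates with a lattice in a prescribed band of frequencies, and then superpose random translates of the lattice to erase what happens outside that band. This last device is the soft covering argument of information theory, cf. \cite{Wy}.

\section{Notation and background results}

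The letters $c$ and $C$ denote positive absolute constants, and the constants implicit in $O(\cdot)$ are also absolute. We write $\gamma_n$ for the standard gaussian measure on $\R^n$, and give $\T^n=(\R/2\pi\mathbb Z)^n$ its Haar probability measure. The space $\C^J$ is identified with $\R^{2J}$, with inner product $\langle\eta,s\rangle=\operatorname{Re}\sum_j\bar\eta_js_j$. If $A\subset\R^D$ is periodic with respect to a lattice, $\dens A$ is the proportion of a period cell that it occupies.

Besides elementary facts on gaussian vectors, we use two classical results. Pr\'ekopa's theorem \cite{Pr} says that the marginals of a log-concave function are log-concave. Minkowski's inclusion says that $-(K-b)\subset d(K-b)$ whenever $K\subset\R^d$ is a convex body with barycenter $b$.

The next proposition is the theorem of Stein and Str\"omberg without the symmetry assumption. We include a proof, which is a variant of the arguments in \cite{StSt}, \cite{Li} and \cite{NaTa}.

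\begin{proposition}\label{upper}
If $d\ge2$ and $K\subset\R^d$ is a convex body containing the origin, then $c(K)\le Cd\log d$.
\end{proposition}

\begin{proof}
Set $K_j:=(1+1/d)^jK$. The dilates of $K$ are nested and $|K_{j+1}|\le3|K_j|$, so it is enough to consider averages over the sets $x+K_j$, $j\in\mathbb Z$. By Minkowski's inclusion, $\widetilde K_j:=K_j-d^{-2}K_j$ is contained in a translate of $(1+1/d)K_j$. Hence $|\widetilde K_j|\le3|K_j|$.

Let $f\ge0$, and let $E$ be a finite disjoint union of bounded measurable sets $E_j$ such that the average of $f$ over $x+K_j$ exceeds $\lambda$ for all $x\in E_j$. The function $\Phi:=\sum_j|K_j|^{-1}\chi_{E_j}*\chi_{\widetilde K_j}$ has integral at most $3|E|$. So the sets $E_j':=E_j\cap\{\Phi\le6\}$ have total measure at least $|E|/2$, and
$$
\frac{\lambda|E|}2\le\int f(y)\sum_j\frac{|E'_j\cap(y-K_j)|}{|K_j|}\,dy.
$$
Fix $y$ for which the sum is not zero. Let $i$ be the least index such that $E_i'\cap(y-K_i)$ contains a point $x$. The indices $j\ge i$ with $(1+1/d)^{j-i}<d^2$ are at most $1+4d\log d$ in number, and each contributes at most $1$. For any larger $j$, if $x'\in y-K_j$ then $x-x'\in K_j-K_i\subset\widetilde K_j$. Together these indices contribute at most $\Phi(x)\le6$. Thus the sum is $O(d\log d)$, and the result follows.
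\end{proof}

\section{Log-concave averages that grow with the radius}

Throughout this section $R$ is a sufficiently large integer, and
\begin{equation}\label{param}
\ell:=\log R,\quad L:=\ell^{1/10},\quad\beta:=\ell^5,\quad w:=\ell^{-2},\quad\xi:=R^2,\quad n:=R^{50}.
\end{equation}
Consider the frequencies $\xi_j:=\xi+j/L$, for integers $|j|\le2L^2$. Their number is $J\le5L^2$, and they lie in $[\xi-2L,\xi+2L]$. Define $\phi:\R\to\C^J$ and $S:\R^n\to\C^J$ by
$$
\phi(u):=\big(\sqrt2\,e^{i\xi_ju}\big)_j,\qquad S(u_1,\dots,u_n):=\frac1{\sqrt n}\sum_{\nu=1}^n\phi(u_\nu).
$$
Let
$$
\Gamma(\zeta):=\frac1{\sqrt{2\pi}}\int_{\xi-6L}^{\xi+6L}e^{-(\zeta-\zeta')^2/2}\,d\zeta',\qquad y:=(\Gamma(\xi_j))_j\in\R^J.
$$
Then $0\le\Gamma\le1$, and $\Gamma(\zeta)\ge1-e^{-L^2/2}$ when $|\zeta-\xi|\le5L$. Finally, set
\begin{equation}\label{W}
W(s):=\int_w^{2w}\alpha\,e^{-\beta^2|s-\alpha y|^2/2}\,d\alpha,\qquad s\in\C^J.
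\end{equation}
Our basic kernel is the probability density $\bar a$ on $\R^n$ proportional to $W(S(u))\,d\gamma_n(u)$. Under it, all the coordinates of $S$ are nearly equal to one real number $\alpha\in[w,2w]$.

Let $\theta$ be uniformly distributed on $[0,1/8]$, independent of everything else, and let $\mathbf 1:=(1,\dots,1)\in\R^n$. For $\zeta\ge R$, consider the image of $W(S(u))\,d\gamma_n(u)$, times the law of $\theta$, under the map
$$
(u,\theta)\mapsto\zeta u+\theta\mathbf 1\pmod{2\pi}.
$$
We denote its density on $\T^n$ by $\widetilde G_\zeta$, and write $G_\zeta:=\widetilde G_\zeta/\int\widetilde G_\zeta$. Thus $G_\zeta$ is the density of $\zeta U+\theta\mathbf 1$ when $U$ has density $\bar a$.

The moments of $G_\zeta$ will be computed in a gaussian model. Let $(X_\zeta)_{\zeta\in\R}$ be a complex process whose real and imaginary parts are independent centered gaussian processes, each with covariance $e^{-(\zeta-\zeta')^2/2}$. Given $\zeta\ge R$, let $m$ be a positive integer minimizing $|m\zeta-\xi|$, and put
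$$
X:=(X_{\xi_j})_j,\quad T:=X_{m\zeta},\quad\Sigma:=\big(e^{-(\xi_j-\xi_{j'})^2/2}\big)_{j,j'},\quad\kappa:=\big(e^{-(\xi_j-m\zeta)^2/2}\big)_j.
$$
The law of $T$ is $\gamma_2$. Let $F_\zeta$ be the density, with respect to $\gamma_2$, of the measure $B\mapsto\E\,[W(X)\chi_B(e^{im\theta}T)]$ on $\C$.

\begin{lemma}\label{transfer}
For every $\zeta\ge R$ and $p\in\{1,2,3\}$,
$$
\int_{\T^n}\widetilde G_\zeta^{\,p}=\int_\C F_\zeta^{\,p}\,d\gamma_2+O(R^{-20}).
$$
\end{lemma}

\begin{proof}
For a bounded function $\psi$ on $\R$, let $P\psi$ be the density on $\T$ of the image of $\psi\,d\gamma_1$ under $u\mapsto\zeta u$. Its $k$-th Fourier coefficient is $\int\psi(u)e^{-ik\zeta u}\,d\gamma_1(u)$. The numbers $k\zeta$ are $R$-separated, and $|k\zeta-\xi|\ge R/2$ for all integers $k\ne m$. Hence
\begin{equation}\label{P}
P1=1+O(e^{-R}),\qquad P(e^{i\xi_j\cdot})(t)=\kappa_je^{imt}+O(e^{-R}),
\end{equation}
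and $|P\psi|\le\|\psi\|_\infty P1$.

Let $\eta\in\C^J$ have independent centered gaussian real coordinates of variance $\beta^2$, so that $e^{-\beta^2|s|^2/2}=\E\,e^{i\langle\eta,s\rangle}$. Write $b(\eta):=\sum_j\kappa_j\eta_j\in\C$, and
$$
Q_\eta:=P\big(e^{i\langle\eta,\phi\rangle/\sqrt n}\big),
$$
$$
\Phi_\eta(\tau):=\E\big[e^{i\langle\eta,X\rangle}\,\big|\,T=\tau\big]=\exp\Big(i\langle b(\eta),\tau\rangle-\tfrac12\langle\eta,\Sigma\eta\rangle+\tfrac12|b(\eta)|^2\Big).
$$
Then $|\Phi_\eta|\le1$, and by (\ref{W}),
\begin{align*}
\widetilde G_\zeta(t)&=\int_w^{2w}\alpha\,\E_{\eta,\theta}\Big[e^{-i\alpha\langle\eta,y\rangle}\prod_{\nu=1}^nQ_\eta(t_\nu-\theta)\Big]\,d\alpha,\\
F_\zeta(\tau)&=\int_w^{2w}\alpha\,\E_{\eta,\theta}\Big[e^{-i\alpha\langle\eta,y\rangle}\Phi_\eta(e^{-im\theta}\tau)\Big]\,d\alpha.
\end{align*}
Expand the $p$-th powers using independent copies $(\eta_l,\theta_l)$, $1\le l\le p$. It is enough to show that the two quantities
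\begin{equation}\label{two}
\Big(\int_\T\prod_{l=1}^pQ_{\eta_l}(t-\theta_l)\,dt\Big)^n\qquad\text{and}\qquad\int\prod_{l=1}^p\Phi_{\eta_l}(e^{-im\theta_l}\tau)\,d\gamma_2(\tau)
\end{equation}
differ by $O(R^{-20})$ in mean. With $b_l:=e^{im\theta_l}b(\eta_l)$, the second one equals $e^x$, where
$$
x:=-\frac12\sum_l\langle\eta_l,\Sigma\eta_l\rangle-\sum_{l<l'}\langle b_l,b_{l'}\rangle .
$$
In particular $x\le0$. By (\ref{P}), the first one has modulus at most $2$. The probability that $|\eta|>\ell^7$ is at most $2^Je^{-\ell^4/4}$, so we may assume that $|\eta_l|\le\ell^7$ for all $l$.

For such $\eta$, Taylor's formula and (\ref{P}) give, uniformly in $t$,
$$
Q_\eta(t)=1+\frac{i\sqrt2}{\sqrt n}\,\langle b(\eta),e^{imt}\rangle-\frac1{2n}P\big(\langle\eta,\phi\rangle^2\big)(t)+O(\ell^Cn^{-3/2}).
$$
The function $P(\langle\eta,\phi\rangle^2)$ is $O(\ell^C)$, and its integral is
$$
\int\langle\eta,\phi\rangle^2\,d\gamma_1=\langle\eta,\Sigma\eta\rangle+O(e^{-R}).
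$$
Also $2\int_\T\langle b_l,e^{imt}\rangle\langle b_{l'},e^{imt}\rangle\,dt=\langle b_l,b_{l'}\rangle$. Therefore the integral over $\T$ in (\ref{two}) is $1+x/n+O(\ell^Cn^{-3/2})$. Since $-\ell^C\le x\le0$, its $n$-th power is $e^x+O(\ell^Cn^{-1/2})$, and $n^{-1/2}=R^{-25}$.
\end{proof}

Set
$$
\Lambda_0:=\frac{32\pi}{3w^2}.
$$
The next lemma says that at resonance $G_\zeta$ behaves like $\Lambda_0$ times a characteristic function. Away from resonance its $L^2$ norm is smaller by a definite factor.

\begin{lemma}\label{moments}
We have $\int W(S)\,d\gamma_n\ge1/(2R)$. Furthermore:

i) If $|\zeta-\xi|\le L$, then
$$
\int G_\zeta^2\ge(1-C\ell^{-2})\Lambda_0\qquad\text{and}\qquad\int G_\zeta^3\le(1+C\ell^{-2})\Lambda_0^2.
$$

ii) If $\zeta\ge R$ and $|k\zeta-\xi|\ge5L$ for $k=1,\dots,50$, then $\int G_\zeta^2\le\Lambda_0/3$.
\end{lemma}

\begin{proof}
Let $Y:=X+\beta^{-1}N$, where $N$ is an independent standard gaussian vector in $\R^{2J}$, and let $\Sigma_\beta:=\Sigma+\beta^{-2}I$. Write
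$$
\rho:=\langle\kappa,\Sigma_\beta^{-1}y\rangle,\qquad v:=1-\langle\kappa,\Sigma_\beta^{-1}\kappa\rangle\in(0,1],\qquad A:=\langle y,\Sigma_\beta^{-1}y\rangle.
$$
Conditionally on $Y=\alpha y$, the variable $T$ is distributed as $\alpha\rho+\sqrt v\,Z$, where $Z$ has law $\gamma_2$. Up to a constant factor, $e^{-\beta^2|X-\alpha y|^2/2}$ is the conditional density of $Y$ given $X$, evaluated at $\alpha y$. Hence
\begin{equation}\label{mass}
\E\,W(X)=\frac1{\det(I+\beta^2\Sigma)}\int_w^{2w}\alpha\,e^{-\alpha^2A/2}\,d\alpha,
\end{equation}
and the probability measure $\mu:=F_\zeta\,d\gamma_2/\E W(X)$ is the law of
\begin{equation}\label{mu}
e^{im\theta}\alpha\rho+\sqrt v\,Z.
\end{equation}
Here $\theta$, $\alpha$ and $Z$ are independent, and $\alpha$ has density proportional to $\alpha e^{-\alpha^2A/2}$ on $[w,2w]$.

To estimate $A$ and $\rho$, consider the real gaussian variable
$$
H:=\frac1{\sqrt{2\pi}}\int_{\xi-6L}^{\xi+6L}\operatorname{Re}X_{\zeta'}\,d\zeta'.
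$$
Its covariance with $\operatorname{Re}X_{\zeta'}$ is $\Gamma(\zeta')$, and its variance is at most $12L$. The orthogonal projection of $H$ onto the span of the coordinates of $\operatorname{Re}Y$ has variance $A$. The variable $\operatorname{Re}T-\langle\Sigma_\beta^{-1}\kappa,\operatorname{Re}Y\rangle$ has variance $v$, and its covariance with $H$ is $\Gamma(m\zeta)-\rho$. Thus
\begin{equation}\label{rho}
A\le12L,\qquad|\rho-\Gamma(m\zeta)|\le\sqrt{12Lv}.
\end{equation}
In particular, the density of $\alpha$ is $(1+O(\ell^{-3}))\,2\alpha/(3w^2)$.

Since $\det(I+\beta^2\Sigma)\le(1+\beta^2J)^J=\exp(O(\ell^{1/5}\log\ell))$, (\ref{mass}) gives $\E W(X)\ge1/R$. The first assertion now follows from Lemma \ref{transfer} with $p=1$. Put $I_p:=\int(d\mu/d\gamma_2)^p\,d\gamma_2$, which is at least $1$. The same lemma gives
$$
\int G_\zeta^p=(1+O(R^{-17}))\,I_p,\qquad p=2,3,
$$
so it remains to estimate $I_p$.

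{\em Proof of i).} Here $m=1$. Take $50$ consecutive frequencies $\xi_j$ surrounding $\zeta$. Lagrange interpolation provides real numbers $\pi_j=O(1)$, indexed by these frequencies, such that
$$
\Big|e^{i\zeta u}-\sum_j\pi_je^{i\xi_ju}\Big|\le C(|u|/L)^{50}\qquad(u\in\R).
$$
Now $v$ is the least mean square error of a linear predictor of $\operatorname{Re}T$ from $\operatorname{Re}Y$. Therefore
$$
v\le\int\Big|e^{i\zeta u}-\sum_j\pi_je^{i\xi_ju}\Big|^2d\gamma_1(u)+\beta^{-2}\sum_j\pi_j^2\le C\ell^{-10},
$$
and $\rho=1+O(\ell^{-4})$ by (\ref{rho}).

The first summand in (\ref{mu}) takes values in the sector
$$
\Omega:=\{\tau\in\C:\ \rho w\le|\tau|\le2\rho w,\ 0\le\arg\tau\le1/8\},\qquad|\Omega|=\frac{3\rho^2w^2}{16},
$$
and its density there is $(1+O(\ell^{-3}))/|\Omega|$. Adding $\sqrt vZ$ does not increase the supremum of the density. Hence $d\mu/d\gamma_2\le(1+O(\ell^{-3}))\Lambda_0e^{|\tau|^2/2}$, and
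$$
I_3\le(1+O(\ell^{-3}))\Lambda_0^2\int e^{|\tau|^2}d\mu(\tau)\le(1+O(\ell^{-3}))\Lambda_0^2.
$$
Let $\Omega'$ be the $\ell^{-4}$-neighborhood of $\Omega$. Then $|\Omega'|\le(1+O(\ell^{-2}))|\Omega|$, and $\mu(\Omega')\ge1-O(\ell^{-2})$ by Chebyshev's inequality. By Cauchy-Schwarz,
$$
I_2\ge\frac{\mu(\Omega')^2}{\gamma_2(\Omega')}\ge\frac{2\pi\,\mu(\Omega')^2}{|\Omega'|}\ge(1-O(\ell^{-2}))\Lambda_0.
$$

{\em Proof of ii).} It suffices to show that $I_2\le3/w^2$, since this is less than $\Lambda_0/10$. Suppose first that $v\ge w^2$. If $\mu_z$ is the law of $z+\sqrt vZ$, then
$$
\int\Big(\frac{d\mu_z}{d\gamma_2}\Big)^2d\gamma_2=\frac{e^{|z|^2/(2-v)}}{v(2-v)}.
$$
By (\ref{rho}) we have $|\alpha\rho|\le1$. So $\mu$ is a mixture of measures $\mu_z$ with $|z|\le1$, and by convexity $I_2\le3/w^2$.

Suppose next that $v<w^2$. Then $|m\zeta-\xi|<5L$, for otherwise
$$
v\ge1-\beta^2|\kappa|^2\ge1-\beta^2Je^{-9L^2}\ge1/2.
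$$
By hypothesis $m\ge51>16\pi$, and by (\ref{rho}), $\rho=1+o(1)$ as $R\to\infty$. The angle $m\theta$ is uniform on an interval longer than $2\pi$, so its density on $\T$ is at most $2$. It follows that the first summand in (\ref{mu}) has density at most $(2+o(1))/(3\pi w^2)$, and so does $\mu$. Hence
$$
I_2\le\frac{4+o(1)}{3w^2}\int e^{|\tau|^2/2}\,d\mu(\tau)\le\frac2{w^2}.\qedhere
$$
\end{proof}

The density $\bar a$ need not be log-concave, but it is very close to one that is.

\begin{lemma}\label{convex}
There is an even convex function $V_0:\R^n\to[0,\infty)$, with $V_0(0)=0$ and $V_0(u)\to\infty$ as $|u|\to\infty$, such that $a_0:=e^{-V_0}/\int e^{-V_0}$ satisfies $\|a_0-\bar a\|_1\le R^{-10}$.
\end{lemma}

\begin{proof}
Let $h(s):=\beta^2|s|^2/2$ for $|s|\le1$, and $h(s):=\beta^2(|s|-1/2)$ for $|s|\ge1$. Define
$$
W'(s):=\int_w^{2w}\alpha\,e^{-h(s-\alpha y)}\,d\alpha,\qquad\Psi:=-\log W'.
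$$
Since $h$ is convex, so is $\Psi$, by Pr\'ekopa's theorem. Since $h$ is $\beta^2$-Lipschitz, so is $\Psi$. Thus $\Psi$ is a supremum of affine functions with slopes $|\eta|\le\beta^2$. For each such $\eta$, the Hessian of $u\mapsto\langle\eta,S(u)\rangle$ is diagonal, with entries of modulus at most $\beta^2\sqrt{2J}\,(2\xi)^2/\sqrt n\le1$. Therefore
$$
V_0(u):=\frac{|u|^2}2+\Psi(S(u))-\Psi(S(0))
$$
is a supremum of convex functions. It is even, because $S(-u)$ is the complex conjugate of $S(u)$ and $y$ is real. Hence it is nonnegative. It tends to infinity because $S$ is bounded.

Finally, $0\le W'-W\le e^{-\beta^2/2}$, so by Lemma \ref{moments},
$$
\|a_0-\bar a\|_1\le\frac{2e^{-\beta^2/2}}{\int W(S)\,d\gamma_n}\le4Re^{-\ell^{10}/2}\le R^{-10}.\qedhere
$$
\end{proof}

We now use many copies of this kernel, each of them tuned to a short interval of radii.

\begin{proposition}\label{growth}
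For every sufficiently large integer $R$ there exist a dimension $D\le R^{54}$, an even convex function $V:\R^D\to[0,\infty)$ with $V(0)=0$ and $V(u)\to\infty$ as $|u|\to\infty$, and a continuous function $f_0\ge0$ on $\R^D$, periodic with respect to a lattice and with mean value $1$, such that the averages
$$
g_r(x):=\frac1{\int e^{-V}}\int_{\{V\le4D\}}f_0(x+ru)\,e^{-V(u)}\,du
$$
satisfy
\begin{equation}\label{growthineq}
\int_1^{2R}\dens\{x:\ g_r(x)\ge r/32\}\,dr\ge c\log R.
\end{equation}
\end{proposition}

\begin{proof}
{\em Step 1: Tensor powers.} Let $q:=\lceil20\ell\rceil$ and $\Lambda:=\Lambda_0^q$, so $\Lambda\ge R$. Let $\mathcal G_\zeta$ be the $q$-fold tensor power of $G_\zeta$, a probability density on $\T^{qn}$. Call $\zeta\ge R$ {\em resonant} if it satisfies the hypothesis of Lemma \ref{moments} i), and {\em nonresonant} if it satisfies that of Lemma \ref{moments} ii). In the nonresonant case,
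\begin{equation}\label{off}
\int\mathcal G_\zeta^2\le3^{-q}\Lambda\le R^{-20}\Lambda.
\end{equation}
In the resonant case $\int\mathcal G_\zeta^2\ge\Lambda/2$ and $\int\mathcal G_\zeta^3\le2\Lambda^2$, because $q\ell^{-2}\to0$. The integral of $\mathcal G_\zeta^2$ over $A_\zeta:=\{\mathcal G_\zeta\ge\Lambda/4\}$ is then at least $\Lambda/4$, so by H\"older's inequality
\begin{equation}\label{on}
|A_\zeta|\ge\frac{(\Lambda/4)^3}{(2\Lambda^2)^2}=\frac1{256\Lambda}.
\end{equation}

{\em Step 2: Random translates.} Given $\lambda\in[1,R]$, let $N:=\lceil\Lambda/\lambda\rceil\le2\Lambda/\lambda$. Choose independent uniform points $\sigma_1,\dots,\sigma_N\in\T^{qn}$, the same for all $\zeta$, and set
$$
H_\zeta:=\frac1N\sum_{i=1}^N\mathcal G_\zeta(\cdot-\sigma_i).
$$
If $\zeta$ is nonresonant, (\ref{off}) gives $\E\|H_\zeta-1\|_2^2\le R^{-20}\Lambda/N\le R^{-19}$, so
\begin{equation}\label{off2}
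\E\|H_\zeta-1\|_1\le R^{-9}.
\end{equation}
If $\zeta$ is resonant, then $H_\zeta\ge\Lambda/(4N)\ge\lambda/8$ on the union of the sets $A_\zeta+\sigma_i$. Hence, by (\ref{on}),
\begin{equation}\label{on2}
\E\,|\{H_\zeta\ge\lambda/8\}|\ge1-(1-|A_\zeta|)^N\ge1-e^{-1/(256\lambda)}\ge\frac1{512\lambda}.
\end{equation}

{\em Step 3: The radii.} Let $\mathcal B$ be the set of pairs $b=(i,p)$ of nonnegative integers such that $\frac32\,128^i\le R$ and $p\le\xi/(20L)$. Then
\begin{equation}\label{count}
c\,\ell\,\xi/L\le\#\mathcal B\le R^3.
\end{equation}
Define
$$
r_b:=128^i\Big(1+\frac{10pL}\xi\Big),\qquad I_b:=\Big[r_b,\,r_b\Big(1+\frac L\xi\Big)\Big],\qquad\omega_b:=\frac\xi{r_b}.
$$
We have $128^i\le r_b\le\frac32\,128^i$. The intervals $I_b$ are disjoint and lie in $[1,2R]$.

Let $r\in I_b$. Then $\omega_br$ is resonant. We claim that $\omega_{b'}r$ is nonresonant for every $b'=(i',p')\ne b$. Clearly $\omega_{b'}r\ge\xi/R=R$. We must check that $|kr/r_{b'}-1|\ge5L/\xi$ for $1\le k\le50$. If $i'<i$, then $kr/r_{b'}\ge2$. If $i'>i$, then $kr/r_{b'}\le50\cdot1.6/128=5/8$. If $i'=i$ and $k\ge2$, then $kr/r_{b'}\ge4/3$. Finally, if $i'=i$ and $k=1$, then
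$$
|r-r_{b'}|\ge8.5\cdot128^iL/\xi\ge5r_{b'}L/\xi.
$$

{\em Step 4: Conclusion.} Let $D:=qn\,\#\mathcal B\le R^{54}$, and write $x=(x^b)_{b\in\mathcal B}\in\R^D$, with $x^b\in\R^{qn}$. For each $b$, let $H^b_\zeta$ be the random density of Step 2 with $\lambda=r_b$. By construction, $H^b_\zeta$ is the density of $\zeta U+\Theta^b$, where $U$ has density $\bar a^{\otimes q}$ and $\Theta^b$ is an independent point of $\T^{qn}$ whose law does not depend on $\zeta$.

Lift the product of the laws of the $\Theta^b$ to $\R^D$, by the map $x\mapsto(\omega_bx^b)_b$. This gives a periodic positive measure $f_1$, which we normalize to have mean value $1$. Let $\bar{\mathbf a}$ be the tensor product of $q\,\#\mathcal B$ copies of $\bar a$, and let a subscript $r$ denote dilation by $r$ preserving the integral. Then
$$
f_1*\bar{\mathbf a}_r(x)=\prod_{b\in\mathcal B}H^b_{\omega_br}(\omega_bx^b).
$$
Write $\|\cdot\|$ for the mean of the absolute value over a period cell. All the factors above are probability densities in separate variables. So if $r\in I_b$, Step 3 and (\ref{off2}) give
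\begin{equation}\label{err1}
\E\,\big\|f_1*\bar{\mathbf a}_r-H^b_{\omega_br}(\omega_bx^b)\big\|\le R^3R^{-9}=R^{-6}.
\end{equation}

Let $V$ be the sum of $q\,\#\mathcal B$ copies of $V_0$ in separate variables, and let
$$
\mathbf a:=\frac{e^{-V}\chi_{\{V\le4D\}}}{\int e^{-V}}.
$$
By convexity $V(2u)\ge2V(u)$, so $\int e^{-V/2}\le2^D\int e^{-V}$. Thus the truncation removes a mass of at most $2^De^{-2D}\le R^{-6}$. Together with Lemma \ref{convex}, this gives $\|\mathbf a-\bar{\mathbf a}\|_1\le2R^{-6}$. Choose a smooth compactly supported probability density $\psi$ so concentrated at the origin that $\|\psi*\mathbf a_r-\mathbf a_r\|_1\le R^{-6}$ for all $r\ge1$, and set $f_0:=f_1*\psi$. Since $\mathbf a$ is even, $g_r=f_1*\psi*\mathbf a_r$. Now $\|f_1*\varphi\|\le\|\varphi\|_1$ for every $\varphi\in L^1(\R^D)$, so by (\ref{err1}),
$$
\E\,\big\|g_r-H^b_{\omega_br}(\omega_bx^b)\big\|\le4R^{-6}\le10^{-5}\qquad(r\in I_b).
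$$
Using (\ref{on2}), Chebyshev's inequality and $r\le2r_b$, we obtain for $r\in I_b$
$$
\E\,\dens\{g_r\ge r/32\}\ge\E\,\dens\{g_r\ge r_b/16\}\ge\frac1{512r_b}-\frac{16\cdot10^{-5}}{r_b}\ge\frac1{600r_b}.
$$
Each interval $I_b$ therefore contributes at least $L/(600\xi)$ to the expectation of the integral in (\ref{growthineq}). By (\ref{count}), this expectation is at least $c\ell$. So (\ref{growthineq}) holds for some choice of the translates.
\end{proof}

\begin{remark}
The angle $\theta$ is there to deal with harmonics. A lattice that resonates with the kernel at radius $r$ does so again at $r/2,r/3,\dots$, and this would spoil the averages at smaller scales. At the $m$-th harmonic, however, the arc described by $\theta$ is $m$ times longer, which lowers $\int G_\zeta^2$ by a constant factor. Step 1 turns this factor into a power of $R$, and Step 2 then erases the harmonic.
\end{remark}

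\section{Weak type $(1,1)$ bounds for off-center convex bodies}

\begin{theorem}\label{theoremmain}
There is an absolute constant $c>0$ with the following property. For every $d\ge2$ there exist a convex body $K=-K\subset\R^d$ and a point $e$ on its boundary such that, for all $\varepsilon\in(0,1)$,
$$
c(K+\varepsilon e)\ge c\,\varepsilon\,d\log d.
$$
In particular, (\ref{main}) holds.
\end{theorem}

\begin{proof}
The weak type constant is always at least $1$, by the Lebesgue differentiation theorem, so we may assume that $d$ is large. Apply Proposition \ref{growth} with $R:=\lfloor d^{1/120}\rfloor$, and let $k:=d-D-1$. Since $D\le d^{0.45}$, we have $k\ge d/2$ and $4D\le\sqrt k$. Define
$$
K:=\Big\{(t,u,z)\in\R\times\R^D\times\R^k:\ |t|+\frac{V(u)}k+\|z\|_\infty\le1\Big\},\qquad e:=(1,0,0).
$$
This is a symmetric convex body, and $e$ lies on its boundary. The fiber of $K$ over $(t,u)$ has volume $2^k(1-|t|-V(u)/k)_+^k$, which is at most $2^ke^{-k|t|-V(u)}$. Thus
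\begin{equation}\label{vol}
|K|\le\frac{2^{k+1}}k\int e^{-V}.
\end{equation}
If $|t|\le1/k$ and $V(u)\le4D$, then $s:=|t|+V(u)/k\le2/\sqrt k$, and the volume of the fiber is
\begin{equation}\label{fiber}
2^k(1-s)^k\ge2^k\exp(-ks-ks^2)\ge2^k\exp(-5-V(u)).
\end{equation}

For large $T$, let
$$
f(t,x,z):=\frac k2\,\chi_{[-1/k,1/k]}(t)\,f_0(x)\,\chi_{[-T,T]^{D+k}}(x,z).
$$
Then $\|f\|_1/(2T)^{D+k}\to1$ as $T\to\infty$. Fix $T_0$ such that $2RK\subset[-T_0,T_0]^d$. Let $r\in[1,2R]$, and let all the coordinates of $(x,z)$ have modulus at most $T-T_0$. The set
$$
(-\varepsilon r,x,z)+r(K+\varepsilon e)=(0,x,z)+rK
$$
is admissible in (\ref{HL}) at the point $(-\varepsilon r,x,z)$. Integrating $f$ over it, and using (\ref{vol}) and (\ref{fiber}), we get
\begin{align*}
M_{K+\varepsilon e}f(-\varepsilon r,x,z)&\ge\frac1{|K|}\cdot\frac k2\cdot\frac2{kr}\cdot2^k\int_{\{V\le4D\}}f_0(x+ru)\exp(-5-V(u))\,du\\
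&\ge\frac{\exp(-5)\,k}{2}\cdot\frac{g_r(x)}r.
\end{align*}
The right hand side is at least $\lambda:=\exp(-5)\,k/64$ whenever $g_r(x)\ge r/32$, and $\lambda$ does not depend on $r$. Integrate in the first variable, which is $-\varepsilon r$. By Fatou's lemma and (\ref{growthineq}),
$$
\liminf_{T\to\infty}\frac{|\{M_{K+\varepsilon e}f\ge\lambda\}|}{\|f\|_1}\ge\varepsilon\int_1^{2R}\dens\{g_r\ge r/32\}\,dr\ge c\,\varepsilon\log R.
$$
Hence $c(K+\varepsilon e)\ge c\,\varepsilon\lambda\log R\ge c'\varepsilon\,d\log d$.

Since $K+\varepsilon e$ contains the origin, taking $\varepsilon=1/2$ gives the lower bound in (\ref{main}). The upper bound is Proposition \ref{upper}.
\end{proof}

The bodies in the theorem satisfy $(1-\varepsilon)K\subset K+\varepsilon e\subset(1+\varepsilon)K$. So the order $d\log d$ persists if either of the two hypotheses of Stein and Str\"omberg, symmetry or convexity, is only required to hold approximately.

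\begin{corollary}\label{metric}
Let $d\ge2$, $0<\varepsilon\le1/2$ and $A:=(1+\varepsilon)/(1-\varepsilon)$.

i) There is a convex, positively homogeneous gauge $p_+$ on $\R^d$, with $p_+(-x)\le Ap_+(x)$ for all $x$, whose maximal operator has weak type $(1,1)$ constant at least $c\,\varepsilon\,d\log d$.

ii) There is a translation invariant metric on $\R^d$ with the following properties. Its balls centered at $0$ are the dilates of a symmetric set $B$ such that $(1-\varepsilon)K\subset B\subset(1+\varepsilon)K$ for some symmetric convex body $K$. Every ball of radius $r$ has Lebesgue measure exactly $|B|\,r^{Ad}$. Its centered maximal operator has weak type $(1,1)$ constant at least $c\,\varepsilon\,d\log d$.
\end{corollary}

\begin{proof}
Let $K$ and $e$ be as in Theorem \ref{theoremmain}, and let $p_\pm$ be the gauge of $K\pm\varepsilon e$. Then $p_-(x)=p_+(-x)$, and the inclusions above give $p_\mp\le Ap_\pm$. This proves i).

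For ii), let $p:=\min\{p_+,p_-\}$, which is the gauge of the symmetric set $B:=(K+\varepsilon e)\cup(K-\varepsilon e)$. Using the triangle inequality for whichever of $p_\pm$ attains the minimum at $x$, we obtain $p(x+y)\le p(x)+Ap(y)$. For $0\le s\le1$ we have $(1+As)^{1/A}\le1+s\le1+s^{1/A}$. Applying this with $s=p(y)/p(x)$, where we may assume $p(y)\le p(x)$, shows that $p^{1/A}$ is subadditive. So $p(x-y)^{1/A}$ is a metric, and its ball of radius $r$ about $x$ is $x+r^AB$. Finally, $B\supset K+\varepsilon e$ and $|B|\le2|K|$. Therefore the centered maximal operator of this metric dominates $\frac12M_{K+\varepsilon e}$.
\end{proof}

\begin{remark}
The spaces in Corollary \ref{metric} ii) are Ahlfors-David regular of dimension $Ad$, with regularity constant $1$ once the measure is normalized. So the upper bound of \cite{NaTa} is attained on $\R^d$ with Lebesgue measure.

The displacement $\varepsilon$ is used only in the last step of the proof of Theorem \ref{theoremmain}, where it makes different radii detect different values of the first coordinate. When $\varepsilon=0$ the argument gives nothing, and we do not know whether (\ref{SS}) is sharp for centered symmetric bodies. Corollary \ref{metric} does show that no improvement of its order can be stable under fixed small perturbations of the ball.
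\end{remark}

\end{document}
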